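\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{plain}
\newtheorem*{repmain}{Theorem \ref{thm:main}}
\newtheorem*{repgeneral}{Theorem \ref{thm:general}}

\newcommand{\Ot}{\widetilde{O}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Search}{\textsc{Search}}
\newcommand{\np}{Ne\v{s}et\v{r}il and Poljak}

\title{Induced Patterns as Easy as Their Largest Clique}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For a fixed \emph{pattern} graph $H$ on $k$ vertices, the induced subgraph
isomorphism problem asks whether an $n$-vertex \emph{host} graph has an
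induced copy of $H$. The universal algorithm of \np\ handles every pattern
with exponent about $\omega k/3$, where $\omega$ is the exponent of matrix
multiplication. Bl\"aser, Komarath and Sreenivasaiah found infinitely many
patterns that need only the time this algorithm spends on $k-1$ vertices.

We show that the saving can be a constant fraction of $k$, and that matrix
multiplication is not needed for it. Our patterns are the complete split
graphs $S_{a,b}$, in which a clique on $a$ vertices is fully joined to an
independent set on $b$ vertices. We prove the following.
\begin{enumerate}
\item For every $k\ge5$, some $k$-vertex pattern has a deterministic
combinatorial algorithm with running time
$O(n^{(2-\sqrt2)k+3})\le O(n^{0.586k+3})$. For large $k$ this beats the
universal algorithm even if $\omega=2$.
\item If $(2-\sqrt2)k+2\le t\le k$, then the $k$-vertex complete split graph
with clique number $t$ can be detected combinatorially in time $\Ot(n^t)$.
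A smaller exponent would give a faster combinatorial algorithm for
$t$-clique.
\item For all $a$ and $b$, the pattern $S_{a,b}$ can be detected
combinatorially with exponent $\max\{a+1,\ b+2+a^2/(2(a+b))\}$.
\end{enumerate}
The algorithms rest on a decomposition theorem for graphs with no induced
$S_{a,b}$.
\end{abstract}

\section{Introduction}

In the \emph{induced subgraph isomorphism problem} for a pattern graph $H$,
the input is a host graph $G$ on $n$ vertices, and we must decide whether
some set of vertices of $G$ induces a copy of $H$. We regard $H$ as fixed and
write $k$ for its number of vertices. Exhaustive search takes $O(n^k)$ time.
This paper is about how small the exponent can be, as a function of $k$, when
the pattern is well chosen.

Itai and Rodeh \cite{IR78} detected triangles by matrix multiplication. \np\
\cite{NP85} extended their method to all patterns, and Eisenbrand and
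Grandoni \cite{EG04} refined it for $k$ not divisible by $3$. The resulting
\emph{universal algorithm} splits $k$ into three nearly equal parts
$k_1,k_2,k_3$. Its exponent is $\omega(k_1,k_2,k_3)$, the exponent of
multiplying an $n^{k_1}\times n^{k_2}$ matrix by an $n^{k_2}\times n^{k_3}$
matrix. A recent preprint \cite{OAI26} shows $\omega\le9/4$, which gives
$3k/4+O(1)$. No progress on matrix multiplication can bring this exponent
below $2k/3$, because one of the three matrices involved has at least
$n^{2k/3}$ entries.

Bl\"aser, Komarath and Sreenivasaiah gave the first infinite family of
patterns that improves on the universal algorithm.

\begin{theorem}[\cite{BKS18}]\label{thm:bks}
For every power of two $j\ge2$, there is a pattern on $3j$ vertices whose
induced copies can be detected in randomized time $O(n^{\omega(j,j-1,j)})$.
\end{theorem}

This is the time that the universal algorithm takes on $3j-1$ vertices.
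Dalirrooyfard, Vuong and Vassilevska Williams \cite{DVV19} obtained the same
saving of one vertex for every $k\ge3$. Agrawal and Komarath \cite{AK26}
trace to \cite{NP85} the question of whether some patterns admit a
significantly better algorithm. As of October 2026 they record only one
family with an improvement, and a slight one.

The picture is similar for \emph{combinatorial} algorithms, which avoid fast
matrix multiplication. Every pattern other than the clique and the
independent set can be detected in $O(n^{k-1})$ time, and paths and odd
cycles in $O(n^{k-2})$ time \cite{BKS18}. We know of no earlier family for
which the saving in the exponent grows with $k$.

\subsection*{Our Results}

The \emph{complete split graph} $S_{a,b}$ consists of a clique on $a$
vertices, an independent set on $b$ vertices, and all edges between the two.
Its clique number is $a+1$. Our main theorem says that, over a wide range of
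parameters, finding $S_{a,b}$ costs no more than the exhaustive search for
this clique.

\begin{repmain}
Let $k$ and $t$ be integers with $(2-\sqrt2)k+2\le t\le k$. The induced
subgraph isomorphism problem for the $k$-vertex pattern $S_{t-1,k-t+1}$ has a
deterministic combinatorial algorithm with running time $\Ot(n^t)$. In
particular, for every $k\ge5$ some $k$-vertex pattern can be detected in time
$O(n^{(2-\sqrt2)k+3})$.
\end{repmain}

Here $2-\sqrt2<0.586$. The exponents in Theorem~\ref{thm:bks} and in
\cite{DVV19} are at least $2(k-1)/3$, whatever the value of $\omega$. Ours is
smaller for all $k\ge46$, and the gap grows linearly with $k$. For example,
the $48$-vertex pattern of Theorem~\ref{thm:bks} has exponent
$\omega(16,15,16)\ge32$, while the $48$-vertex pattern $S_{29,19}$ is
detected in time $\Ot(n^{30})$.

The exponent $t$ cannot be lowered by a combinatorial algorithm unless the
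same can be done for $t$-clique (Corollary~\ref{cor:tight}).
Theorem~\ref{thm:main} is a special case of a bound that covers every
complete split graph.

\begin{repgeneral}
Let $a\ge0$ and $b\ge1$. The induced subgraph isomorphism problem for
$S_{a,b}$ has a deterministic combinatorial algorithm with running time
$\Ot(n^{f(a,b)})$, where
\[
 f(a,b)=\max\Bigl\{a+1,\ b+2+\frac{a^2}{2(a+b)}\Bigr\}.
\]
\end{repgeneral}

We also obtain:
\begin{itemize}
\item An $\Ot(n^{5k/8+2})$ time algorithm for the balanced pattern
$S_{k/2,k/2}$.
\item The same bounds for the complement of $S_{a,b}$, which is a $b$-clique
together with $a$ isolated vertices.
\item For large $k$, a set of $2^{\Omega(k^2)}$ patterns on $k$ vertices that
can all be detected in time $O(n^{0.66k})$ (Corollary~\ref{cor:many}).
\end{itemize}

\subsection*{Technique}

We design an exhaustive search that is fast whenever the host graph has no
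induced $S_{a,b}$. If the search runs for too long, we know that a copy
exists. This lets us use the structure of $S_{a,b}$-free graphs throughout
the analysis.

Call a set of vertices a \emph{cluster} if it contains no independent set of
size $b$. In an $S_{a,b}$-free graph, the common neighbourhood of an
$a$-clique is a cluster. Also, an independent $b$-set has only a bounded
number of common neighbours in each cluster. We show in
Theorem~\ref{thm:decomp} that the vertex set of such a graph splits into
three parts:
\begin{enumerate}
\item vertices of degree $O(n^{1-1/k})$;
\item a union of $\Ot(n^{1/k})$ clusters;
\item a set in which every $a$-clique has fewer than $n^{1/k}$ common
neighbours.
\end{enumerate}
If a clique vertex of the desired copy lies in the first part, we guess it
and recurse on its neighbourhood, which is polynomially smaller. Repeating
this $a$ times gives the term $a^2/(2(a+b))$ in the exponent. Clique vertices
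in the second part are nearly determined by the independent set of the copy.
Clique vertices in the third part have few neighbours, on average, in any
union of large clusters. We combine the last two facts by running two
searches side by side, one starting from the clique and one from the
independent set.

\subsection*{Other related work}

The work closest to ours in method is that of Abboud, Akmal and Fischer
\cite{AAF26}, who detect induced $4$-cycles combinatorially in time
$O(n^{2.84})$. Building on Gy\'arf\'as, Hubenko and Solymosi \cite{GHS02},
they repeatedly remove large cliques found in common neighbourhoods until a
sparse graph remains. We take from them the idea of such a decomposition and
the word ``cluster''. Our counting arguments follow K\H{o}v\'ari, S\'os and
Tur\'an \cite{KST54} and the method of dependent random choice \cite{FS11}.
Loh, Tait, Timmons and Zhou \cite{LTTZ18} combined such counting with
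Ramsey's theorem for graphs with a forbidden induced biclique.

Complete split patterns with a small independent side have been studied
before. Kloks, Kratsch and M\"uller \cite{KKM00} detect the diamond $S_{2,2}$
by examining vertex neighbourhoods. Vassilevska \cite{Vas08} gave a
combinatorial $O(n^{k-1})$ time algorithm for $S_{k-2,2}=K_k-e$.
Censor-Hillel, Even, Vassilevska Williams and Wallheimer \cite{CEVW26} locate
a diamond by sampling an edge of a large clique that overlaps it, and our
example in Section~\ref{sec:example} samples in a similar way.

On the side of hardness, a pattern that contains a $t$-clique or an
independent $t$-set is at least as hard as $t$-clique \cite{DVV19}. Induced
paths and cycles are at least as hard as cliques of size $3k/4-O(1)$
\cite{DV22}.

Finally, the introduction of \cite{AASW26} reports very recent algebraic
speed-ups for several problems, including clique detection. We have not been
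able to consult the clique result, and we do not claim that our exponent is
below that of every algebraic algorithm. Our comparison is with the
algorithms discussed above, for any value of $\omega$. Our optimality
statement concerns combinatorial algorithms.

\section{Preliminaries}

Graphs are simple and undirected. The host graph $G=(V,E)$ has $n$ vertices
and is given by its adjacency matrix, and we work on a Word-RAM. The numbers
$a$, $b$ and $k=a+b$ are constants. The notation $\Ot(\cdot)$ hides a factor
$(\log n)^{c}$, where $c$ may depend on $k$.

For $X\subseteq V$, we write $N(X)$ for the set of \emph{common} neighbours
of $X$, that is, the vertices adjacent to every vertex of $X$. Thus
$N(\emptyset)=V$. For sets $X$ and $Y$, not necessarily disjoint, $e(X,Y)$ is
the number of adjacent pairs $(x,y)\in X\times Y$.

A \emph{copy} of $S_{a,b}$ is a pair $(Q,J)$, where $Q$ is an $a$-clique and
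$J\subseteq N(Q)$ is an independent $b$-set. A graph with no copy is
\emph{$S_{a,b}$-free}. We use the constants
\[
 R=2^k\qquad\text{and}\qquad M=2R^{R+1}.
\]
The Erd\H{o}s--Szekeres bound \cite{ES35} says that any $\binom{a+b-1}{a}$
vertices contain an $(a+1)$-clique or an independent $b$-set. Hence so do any
$R$ vertices. We refer to this fact as Ramsey's theorem.

\section{A Motivating Example: Induced-$S_{a,a}$ Isomorphism}
\label{sec:example}

We first sketch a randomized $O(n^{3k/4+1})$ time algorithm for $S_{a,a}$,
where $k=2a$. It shows in a simple setting why a linear saving is possible.
The later sections do not depend on it.

Let $(Q,J)$ be a copy. If $|N(Q)|\le\sqrt n$, we find a copy by trying all
$a$-cliques and searching every common neighbourhood of at most this size.
This takes $O(n^{3a/2+1})$ time.

Now suppose that $|N(Q)|>\sqrt n$. By Ramsey's theorem, a constant fraction
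of the $a$-subsets of $N(Q)$ are cliques or independent sets. So if we draw
$O(n^{a/2})$ random $a$-subsets of $V$, then with constant probability one of
them, say $Q'$, is a clique or an independent set inside $N(Q)$. The set
$C=N(Q')$ then contains $Q$.

If $Q'$ is independent, we look for an $a$-clique in $C$ and obtain a copy.
If $Q'$ is a clique, we look for an independent $a$-set in $C$, which again
gives a copy. If there is none, then any $R$ vertices of $C$ contain an
$a$-clique. We now run through all independent $a$-sets $J'$ of $G$. For each
one we inspect $R$ vertices of $N(J')\cap C$, or all of them if there are
fewer. When $J'=J$, the inspected vertices contain an $a$-clique, and we have
a copy. Each sample costs $O(n^{a+1})$ time, so the total is again
$O(n^{3a/2+1})$.

The saving has two sources. If $N(Q)$ is small, then $Q$ leaves few choices
for $J$. If $Q$ lies in a known set with no large independent set, then $J$
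leaves few choices for $Q$. The loss occurs in between, when common
neighbourhoods have size about $\sqrt n$. The next section shows that a
pattern-free graph with many such neighbourhoods is sparse, so it has far
fewer than $n^a$ cliques to try.

\section{Clusters in pattern-free graphs}

Throughout this section, $a,b\ge1$ and $n\ge2$.

\begin{definition}
A \emph{cluster} is a set of vertices that contains no independent $b$-set.
For $X\subseteq V$, let $\kappa(X)$ be the maximum of $|N(Q)\cap X|$ over all
$a$-cliques $Q$ of $G$, and let $\kappa(X)=0$ if there is no $a$-clique.
\end{definition}

Subsets of clusters are clusters. The absence of the pattern is used through
the following two facts.

\begin{proposition}\label{prop:basic}
Let $G$ be $S_{a,b}$-free.
\begin{enumerate}
\item For every $a$-clique $Q$, the set $N(Q)$ is a cluster.
\item For every independent $b$-set $J$ and every cluster $C$, we have
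$|N(J)\cap C|<R$.
\end{enumerate}
\end{proposition}
\begin{proof}
The first part restates the assumption. For the second, any $R$ vertices of
$N(J)\cap C$ would contain an $a$-clique by Ramsey's theorem. This clique and
$J$ would form a copy.
\end{proof}

We next give two ways to find a large common neighbourhood. The first needs
only small clusters, but it loses a factor $\rho^a$ at density $\rho$.

\begin{lemma}\label{lem:kst}
Let $\rho>0$, and let $Y\neq\emptyset$ be a disjoint union of clusters, each
with at least $2R/\rho$ vertices. If $e(X,Y)\ge\rho|X||Y|$, then
\[
 \kappa(X)\ge\Bigl(\frac{\rho}{2R}\Bigr)^a|X|.
\]
\end{lemma}
\begin{proof}
We may assume $X\ne\emptyset$. By averaging, one of the clusters, say $C$,
satisfies $e(X,C)\ge\rho|X||C|$.

Consider a subset of $C$ of size $u\ge R$. Each of its $R$-subsets contains
an $a$-clique. So it contains at least
\[
 \binom uR\Big/\binom{u-a}{R-a}=\binom ua\Big/\binom Ra\ge(u/R)^a
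\]
cliques of size $a$. Hence a subset of $C$ of any size $u$ contains at least
$g(u)=(\max\{u-R,0\}/R)^a$ such cliques. The function $g$ is convex and
non-decreasing, and $\rho|C|\ge2R$. Therefore
\[
 \sum_{\substack{Q\subseteq C\\ Q\text{ an $a$-clique}}}|N(Q)\cap X|
 \ \ge\ \sum_{x\in X}g(|N(x)\cap C|)
 \ \ge\ |X|\,g(\rho|C|)
 \ \ge\ |X|\Bigl(\frac{\rho|C|}{2R}\Bigr)^a.
\]
The sum on the left has at most $|C|^a$ terms, and the lemma follows.
\end{proof}

The second way needs a cluster of size about $\rho^{-b}$, but it loses only a
single factor $\rho$.

\begin{lemma}\label{lem:boost}
Let $G$ be $S_{a,b}$-free, let $X\subseteq V$, and let $\rho|X|\ge R$.
Suppose that $C$ is a cluster with $|C|\ge M\rho^{-b}$, and that every vertex
of $C$ has at least $\rho|X|$ neighbours in $X$. Then
\[
 \kappa(X)\ge\frac{\rho|X|}{2R^R}.
\]
\end{lemma}
\begin{proof}
Count the pairs $(v,J)$ where $v\in C$ and $J\subseteq N(v)\cap X$ is an
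independent $b$-set. By Proposition~\ref{prop:basic}(2), there are at most
$R|X|^b$ of them. So for some $v\in C$, the set $U=N(v)\cap X$, of size
$u\ge\rho|X|\ge R$, contains at most
\[
 \frac{R|X|^b}{|C|}\le\frac{(\rho|X|)^b}{2R^R}\le\frac{u^b}{2R^R}
\]
independent $b$-sets.

The set $U$ has at least $u^R/R^R$ subsets of size $R$. At most $u^R/(2R^R)$
of them contain an independent $b$-set. By Ramsey's theorem, each of the
others contains an $(a+1)$-clique. One such clique lies in at most
$u^{R-a-1}$ subsets of size $R$. Hence $U$ contains at least $u^{a+1}/(2R^R)$
cliques of size $a+1$. There are at most $u^a$ cliques of size $a$ in $U$, so
one of them has at least $u/(2R^R)$ common neighbours in $U\subseteq X$.
\end{proof}

We extract clusters by the greedy procedure below, which we call
\emph{peeling}. Its routine proof is in the appendix.

\begin{proposition}\label{prop:peel}
Given $X\subseteq V$, a family $\F$ of subsets of $V$ and a threshold
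$\tau\ge1$, we can partition $X$ in time $O((|\F|+1)\,n\log n)$ into
\emph{pieces} $C_1,\dots,C_T$ and a \emph{remainder} $Z$ such that:
\begin{enumerate}
\item every piece has at least $\tau$ vertices and lies in a member of $\F$;
\item $|S\cap Z|<\tau$ for every $S\in\F$;
\item $|S\cap(C_i\cup\dots\cup C_T)|\le2|C_i|$ for every $S\in\F$ and every
$i$.
\end{enumerate}
\end{proposition}

We can now prove the decomposition theorem. Peeling with threshold $q$ could
in general produce $n/q$ pieces. Among the vertices of high degree in a
pattern-free graph, it produces only about $q$.

\begin{theorem}\label{thm:decomp}
Let $q=n^{1/k}$, and let $L$ be the set of vertices of degree less than
$2Mn/q$. Peel $V\setminus L$ with threshold $q$ and the family
$\{N(Q): Q\text{ an $a$-clique of }G\}$, obtaining pieces $C_1,\dots,C_T$ and
a remainder $Z$. Then $\kappa(Z)<q$. If $G$ is $S_{a,b}$-free, then every
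piece is a cluster and $T\le1+q\ln n$.
\end{theorem}
\begin{proof}
The bound on $\kappa(Z)$ is Proposition~\ref{prop:peel}(2). Let $G$ be
$S_{a,b}$-free. The pieces are clusters by Proposition~\ref{prop:basic}(1).
Put $\rho=M/q$ and $X_i=C_i\cup\dots\cup C_T$. We will show that
$|C_i|\ge|X_i|/q$ for every $i\le T$.

Let $W$ be the set of vertices of $G$ with at least $\rho|X_i|$ neighbours in
$X_i$. Every vertex of $X_i$ has degree at least $2\rho n$, so
$e(V,X_i)\ge2\rho n|X_i|$. The vertices outside $W$ account for at most
$\rho n|X_i|$ of these pairs. Hence $W\neq\emptyset$ and
\[
 e(W,X_i)\ge\rho'|W||X_i|,\qquad\text{where }\rho'=\rho n/|W|\ge\rho.
\]
The set $X_i$ is a disjoint union of clusters of size at least
$q=M/\rho\ge2R/\rho'$. We apply Lemma~\ref{lem:kst} with $X=W$ and $Y=X_i$.
Since $a\ge1$ and $n=(M/\rho)^{a+b}$, it gives
\[
 \kappa(W)\ge\Bigl(\frac{\rho n}{2R|W|}\Bigr)^a|W|
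 \ge\Bigl(\frac{\rho}{2R}\Bigr)^a n
 =\Bigl(\frac{M}{2R}\Bigr)^aM^b\rho^{-b}\ge M\rho^{-b}.
\]
So there is an $a$-clique $Q$ for which the cluster $C=N(Q)\cap W$ has at
least $M\rho^{-b}$ vertices.

Every vertex of $C$ has at least $\rho|X_i|$ neighbours in $X_i$, and
$\rho|X_i|\ge\rho q=M\ge R$. Proposition~\ref{prop:peel}(3) and
Lemma~\ref{lem:boost} now give
\[
 2|C_i|\ge\kappa(X_i)\ge\frac{\rho|X_i|}{2R^R}=\frac{R|X_i|}{q}
 \ge\frac{2|X_i|}{q}.
\]
Thus $|X_{i+1}|\le(1-1/q)|X_i|$ for all $i<T$. If $T\ge1$, then
$1\le|X_T|\le ne^{-(T-1)/q}$, which is the claimed bound on $T$.
\end{proof}

The last lemma of this section says that the remainder is sparsely connected
to any union of large clusters.

\begin{lemma}\label{lem:moment}
Let $m\ge a$ and $q,s\ge1$ satisfy $qs^m\ge n$. Let $\kappa(Z)<q$, and let
$Y$ be a disjoint union of clusters, each with at least $s$ vertices. Then
\[
 \sum_{x\in Z}|N(x)\cap Y|^m=O(q\log n)\cdot|Y|^m.
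\]
\end{lemma}
\begin{proof}
We may assume $Y\neq\emptyset$. For $0<\rho\le1$, let $Z_\rho$ be the set of
vertices of $Z$ with at least $\rho|Y|$ neighbours in $Y$. We claim that
$|Z_\rho|\le q(2R/\rho)^m$. If $2R/\rho>s$, this holds because $qs^m\ge n$.
Otherwise Lemma~\ref{lem:kst} gives
$q>\kappa(Z_\rho)\ge(\rho/2R)^a|Z_\rho|$, and the claim follows from
$m\ge a$.

Every $x\in Z$ with a neighbour in $Y$ satisfies
$\rho|Y|\le|N(x)\cap Y|<2\rho|Y|$ for some $\rho=2^{-j}$ with
$0\le j\le\lceil\log_2n\rceil$. The vertices belonging to one value of $\rho$
contribute at most $q(2R/\rho)^m(2\rho|Y|)^m=(4R)^mq|Y|^m$ to the sum.
\end{proof}

\section{Pattern graphs much easier than cliques}

Fix $b\ge1$. We define a procedure $\Search_a$ for the pattern $S_{a,b}$ by
recursion on $a$. It is correct on all graphs, and it is fast on
$S_{a,b}$-free graphs.

The procedure $\Search_0$ tries all $b$-subsets of $V$. Now let $a\ge1$. If
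$n<k$ there is no copy, so assume $n\ge k$. Put
\[
 q=n^{1/k},\qquad m=\max\{a,b\},\qquad s=(n/q)^{1/m}.
\]
Thus $q,s>1$ and $n=qs^m$. Comparisons with $q$ and $s$ can be made exactly
by raising both sides to a constant power. The procedure has four steps, and
it stops as soon as it finds a copy.

\paragraph{Step 1.}
Compute $L$, $C_1,\dots,C_T$ and $Z$ as in Theorem~\ref{thm:decomp}. Let
$D=C_1\cup\dots\cup C_T$.

\paragraph{Step 2.}
For each $x\in L$, run $\Search_{a-1}$ on $G[N(x)]$. If it finds a copy of
$S_{a-1,b}$, add $x$ to the clique of that copy.

\paragraph{Step 3.}
A \emph{prefix} is a sequence $P$ of at most $a$ distinct, pairwise adjacent
vertices of $Z$. We also write $P$ for its underlying set. Let
\[
 \F_P=\{N(Q): Q\text{ an $a$-clique containing }P\}\cup\{C_1,\dots,C_T\}.
\]
For every prefix we compute two sets $Y_P$ and $F_P$. For the empty prefix,
they are $Y_\emptyset=V$ and $F_\emptyset=\emptyset$. If $|P|<a$, we peel
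$Y_P$ with the family $\F_P$ and threshold $s$. Let $Y'_P$ be the union of
the pieces. For each $x\in Z\cap N(P)$, let $Px$ be the extended prefix, and
set
\[
 Y_{Px}=Y'_P\cap N(x),\qquad F_{Px}=F_P\cup(Y_P\setminus Y'_P).
\]

\paragraph{Step 4.}
For each prefix $P$, let $d=a-|P|$. For each way of writing $b=b_0+b_1$ with
$b_0,b_1\ge0$, run the two searches below in alternation, one instruction at
a time, until either of them ends.
\begin{description}
\item[Search A.] For each $d$-subset $Q'$ of $D\cap N(P)$ such that
$Q=P\cup Q'$ is a clique, compute $N(Q)\cap F_P$. For each $b_0$-subset $J_0$
of this set and each $b_1$-subset $J_1$ of $Y_P$, test whether
$(Q,J_0\cup J_1)$ is a copy.
\item[Search B.] For each $b_0$-subset $J_0$ of $F_P$ and each $b_1$-subset
$J_1$ of $Y_P$ such that $J=J_0\cup J_1$ is an independent $b$-set, compute
$N(J)\cap D$. For each $d$-subset $Q'$ of this set, test whether
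$(P\cup Q',J)$ is a copy.
\end{description}

We begin the analysis with two properties of the sets built in Step~3.

\begin{lemma}\label{lem:inv}
For every graph $G$ and every prefix $P$:
\begin{enumerate}
\item $N(P)\subseteq Y_P\cup F_P$;
\item $|F_P\cap S|\le|P|\,s$ for every $S\in\F_P$.
\end{enumerate}
\end{lemma}
\begin{proof}
Both statements hold for the empty prefix, and we use induction on $|P|$. A
vertex of $N(Px)$ is adjacent to $x$ and lies in $Y_P\cup F_P$. If it lies in
$Y'_P$, then it lies in $Y_{Px}$. Otherwise it lies in $F_{Px}$. For the
second statement, note that $\F_{Px}\subseteq\F_P$. The remainder
$Y_P\setminus Y'_P$ meets each member of $\F_P$ in fewer than $s$ vertices,
by Proposition~\ref{prop:peel}(2).
\end{proof}

\begin{lemma}\label{lem:correct}
On every graph, $\Search_a$ terminates, and it finds a copy of $S_{a,b}$ if
and only if one exists.
\end{lemma}
\begin{proof}
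We use induction on $a$, the case $a=0$ being clear. All loops are finite,
and only genuine copies are reported. Let $(Q,J)$ be a copy. If $Q$ contains
a vertex $x\in L$, then $G[N(x)]$ has a copy of $S_{a-1,b}$, and Step~2
succeeds.

Otherwise $Q\subseteq D\cup Z$. Let $P$ be any ordering of $Q\cap Z$. Put
$Q'=Q\setminus P$, $J_0=J\cap F_P$ and $J_1=J\setminus F_P$. Then
$Q'\subseteq D\cap N(P)$, and $J_1\subseteq Y_P$ by Lemma~\ref{lem:inv}(1).
For this prefix and $b_0=|J_0|$, each of the two searches tests $(Q,J)$
unless it finds another copy first. So whichever search ends first reports a
copy.
\end{proof}

To bound the cost of Step~4, we give each prefix $P$ of length $r$ a size and
a weight:
\[
 y(P)=\max\{|Y_P|,\ n/s^r\},\qquad
 w(P)=q^{-r}\bigl(y(P)/n\bigr)^m.
\]
Since $r\le m$, we have $q\le y(P)\le n$. We show that the total weight is
small, and then that the cost of a prefix is bounded in terms of its weight.

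\begin{lemma}\label{lem:weight}
If $G$ is $S_{a,b}$-free, then $\sum_Pw(P)=\Ot(1)$, where the sum is over all
prefixes.
\end{lemma}
\begin{proof}
Every member of $\F_P$ is a cluster. So if $|P|<a$, then $Y'_P$ is a disjoint
union of clusters with at least $s$ vertices each. Since $\kappa(Z)<q$,
Lemma~\ref{lem:moment} gives
\[
 \sum_{x\in Z\cap N(P)}|Y_{Px}|^m=O(q\log n)\,|Y'_P|^m
 \le O(q\log n)\,|Y_P|^m.
\]
By induction on $r$, we get $\sum_{|P|=r}|Y_P|^m=\Ot(q^rn^m)$. There are at
most $n^r$ prefixes of length $r$, and $n^r(n/s^r)^m=q^rn^m$. Hence
$\sum_{|P|=r}y(P)^m=\Ot(q^rn^m)$ for each $r\le a$, which proves the lemma.
\end{proof}

Recall that $f(a,b)=\max\{a+1,\ b+2+a^2/(2k)\}$.

\begin{lemma}\label{lem:balance}
Let $P$ be a prefix of length $r$, let $d=a-r$ and $y=y(P)$, and let
$b=b_0+b_1$. Put
\[
 A=y^{d+b_1}s^{b_0},\qquad B=y^{b_1}n^{b_0+1}.
\]
Then $\min\{A,B\}\le n^{f(a,b)}\,w(P)$.
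\end{lemma}
\begin{proof}
Put $\varepsilon=1/k$, and define $\phi$ by $y=n/s^{m\phi}$. Since
$n/s^r\le y\le n$, we have $0\le\phi\le r/m\le1$. In terms of $\phi$,
\[
 \log_ny=1-\phi+\phi\varepsilon,\qquad
 \log_ns=\frac{1-\varepsilon}{m},\qquad
 \log_n\frac1{w(P)}=r\varepsilon+m\phi(1-\varepsilon).
\]
We use $\min\{A,B\}\le A^\phi B^{1-\phi}$. The logarithm to base $n$ of
$A^\phi B^{1-\phi}/w(P)$ is
\begin{align*}
 \lambda
 &=r\varepsilon+m\phi(1-\varepsilon)+(b_1+\phi d)(1-\phi+\phi\varepsilon)
   +\phi b_0\frac{1-\varepsilon}{m}+(1-\phi)(b_0+1)\\
 &=\phi\Bigl(m+\varepsilon b_1+b_0\frac{1-\varepsilon}{m}\Bigr)
   +(1-\phi)(b+1+\phi d)+\varepsilon(r-m\phi+\phi^2d).
\end{align*}
We bound the three terms in turn.
\begin{itemize}
\item Since $\varepsilon\le1/m$, we have
$\varepsilon b_1+b_0(1-\varepsilon)/m\le b/m\le1$.
\item Since $d=a-r\le a-m\phi$ and $2m\ge k$, we have
$\phi d\le\phi(a-m\phi)\le a^2/(4m)\le a^2/(2k)$.
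\item We have $r-m\phi+\phi^2d\le a-m\phi\le(1-\phi)a$, so the last term is
at most $1-\phi$.
\end{itemize}
It follows that
\[
 \lambda\le\phi(m+1)+(1-\phi)\Bigl(b+2+\frac{a^2}{2k}\Bigr).
\]
Both $m+1$ and $b+2+a^2/(2k)$ are at most $f(a,b)$. Hence $\lambda\le f(a,b)$.
\end{proof}

\begin{lemma}\label{lem:step4}
If $G$ is $S_{a,b}$-free, then Steps~1, 3 and 4 take $\Ot(n^{f(a,b)})$ time
in total.
\end{lemma}
\begin{proof}
Step~1 takes $\Ot(n^{a+1})$ time by Proposition~\ref{prop:peel}. In Step~3, a
prefix of length $r<a$ has $|\F_P|\le n^{a-r}+n$. So building this family and
peeling take $\Ot(n^{a-r+1})$ time, and there are at most $n^r$ such
prefixes. Writing down $Y_P$, $F_P$ and $D\cap N(P)$ takes $O(n)$ time per
prefix. In Search~A, computing $N(Q)\cap F_P$ takes $O(n)$ time for each of
the $O(n^a)$ pairs $(P,Q')$ that arise overall. All of this takes
$\Ot(n^{a+1})$ time, and we set it aside.

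Now fix $P$, $b_0$ and $b_1$, and use the notation of
Lemma~\ref{lem:balance}. By Theorem~\ref{thm:decomp}, the set $D$ is a union
of $T=\Ot(q)$ clusters.

Consider Search~A. If $d\ge1$, then $r+1\le m$, so $qs\le n/s^r\le y$.
Lemma~\ref{lem:inv} then gives
\[
 |D\cap N(P)|\le|Y_P|+\sum_{i=1}^T|F_P\cap C_i|\le y+Tas=\Ot(y).
\]
Hence there are $\Ot(y^d)$ choices of $Q'$, and this bound also holds when
$d=0$. For each clique $Q=P\cup Q'$, Lemma~\ref{lem:inv}(2) gives
$|N(Q)\cap F_P|\le as$. So there are $O(s^{b_0}y^{b_1})$ choices of
$(J_0,J_1)$. Apart from the time set aside, Search~A takes $\Ot(A)$ time.

Consider Search~B. There are at most $n^{b_0}y^{b_1}$ choices of $(J_0,J_1)$.
For each independent $b$-set $J$, Proposition~\ref{prop:basic}(2) gives
$|N(J)\cap D|\le RT=\Ot(q)$. We compute this set in $O(n)$ time, and it has
$\Ot(q^d)\le\Ot(n)$ subsets of size $d$. So Search~B takes $\Ot(B)$ time.

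Running the searches in alternation costs at most a constant times the
cheaper of the two. By Lemma~\ref{lem:balance}, this is
$\Ot(n^{f(a,b)}w(P))$, again apart from the time set aside. Summing over all
prefixes with Lemma~\ref{lem:weight} completes the proof.
\end{proof}

\begin{lemma}\label{lem:time}
On $S_{a,b}$-free graphs, $\Search_a$ takes $\Ot(n^{f(a,b)})$ time.
\end{lemma}
\begin{proof}
We use induction on $a$. For $a=0$ the time is $O(n^b)$. For $a\ge1$, by
Lemma~\ref{lem:step4} it remains to bound Step~2. If $x\in L$, then $G[N(x)]$
is $S_{a-1,b}$-free and has $O(n^{1-1/k})$ vertices. Building these graphs
takes $O(n^3)$ time, and $f(a,b)\ge3$. By induction, the recursive calls take
$\Ot(n^{1+(1-1/k)f(a-1,b)})$ time in total. We check this exponent for each
of the two terms in the definition of $f(a-1,b)$:
\begin{align*}
 1+\frac{k-1}{k}\cdot a&\le a+1,\\
 1+\frac{k-1}{k}\Bigl(b+2+\frac{(a-1)^2}{2(k-1)}\Bigr)
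 &=b+2+\frac{a^2}{2k}-\frac{3}{2k}.
\end{align*}
Both are at most $f(a,b)$.
\end{proof}

The general bound now follows by adding a clock.

\begin{theorem}\label{thm:general}
Let $a\ge0$ and $b\ge1$. The induced subgraph isomorphism problem for
$S_{a,b}$ has a deterministic combinatorial algorithm with running time
$\Ot(n^{f(a,b)})$, where
\[
 f(a,b)=\max\Bigl\{a+1,\ b+2+\frac{a^2}{2(a+b)}\Bigr\}.
\]
\end{theorem}
\begin{proof}
By Lemma~\ref{lem:time}, there is a constant $c$ such that $\Search_a$ ends
within $\lceil c\,n^{f(a,b)}(\log_2 n)^c\rceil$ steps on every $S_{a,b}$-free
graph with $n\ge2$ vertices. Run it for this many steps. If it ends, its
answer is correct by Lemma~\ref{lem:correct}. If it does not, then $G$ is not
$S_{a,b}$-free, and we answer yes.
\end{proof}

A copy can be found within the same time bound by the usual self-reduction.
Split $V$ into $k+1$ nearly equal parts, use the decision algorithm to find a
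part whose removal leaves a copy, and repeat. The number of vertices
decreases geometrically.

Our main theorem is the case in which the first term of $f$ dominates.

\begin{theorem}\label{thm:main}
Let $k$ and $t$ be integers with $(2-\sqrt2)k+2\le t\le k$. The induced
subgraph isomorphism problem for the $k$-vertex pattern $S_{t-1,k-t+1}$ has a
deterministic combinatorial algorithm with running time $\Ot(n^t)$. In
particular, for every $k\ge5$ some $k$-vertex pattern can be detected in time
$O(n^{(2-\sqrt2)k+3})$.
\end{theorem}
\begin{proof}
Put $a=t-1$ and $b=k-a$. The inequality $b+2+a^2/(2k)\le a+1$ is equivalent
to $(2k-a)^2\le2k^2-2k$. By assumption $0\le2k-a\le\sqrt2k-1$, and $k\ge5$.
So
\[
 (2k-a)^2\le2k^2-2\sqrt2k+1\le2k^2-2k.
\]
Hence $f(a,b)=t$, and Theorem~\ref{thm:general} applies. For the last
statement take $t=\lceil(2-\sqrt2)k+2\rceil$. This is at most $k$ when
$k\ge5$. It is strictly less than $(2-\sqrt2)k+3$, which absorbs the
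logarithmic factors.
\end{proof}

\section{Algorithms for patterns with a split module}

The saving carries over to patterns that contain a complete split graph in a
suitable position. A set $U\subseteq V(H)$ is a \emph{module} of $H$ if every
vertex outside $U$ is adjacent either to all of $U$ or to none of it.

\begin{theorem}\label{thm:module}
Let $H$ be a pattern on $h$ vertices with a module $U$ that induces $S_{a,b}$
or its complement. Then induced copies of $H$ can be detected
deterministically and combinatorially in time $\Ot(n^{h-a-b+f(a,b)})$.
\end{theorem}
\begin{proof}
By complementing $H$ and $G$ if necessary, we may assume that $U$ induces
$S_{a,b}$. Enumerate the $O(n^{h-a-b})$ induced embeddings $\psi$ of $H-U$
into $G$. For each one, let $V_\psi$ be the set of vertices $v$ outside the
image of $\psi$ with the following property: for every vertex $z$ of $H-U$,
the vertex $v$ is adjacent to $\psi(z)$ exactly when $z$ is adjacent to $U$.
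Then $\psi$ extends to an induced embedding of $H$ if and only if $G[V_\psi]$
has a copy of $S_{a,b}$. We test this with Theorem~\ref{thm:general}.
\end{proof}

\begin{corollary}\label{cor:many}
For all sufficiently large $k$, there are $2^{\Omega(k^2)}$ pairwise
non-isomorphic $k$-vertex patterns that can be detected deterministically and
combinatorially in time $O(n^{0.66k})$.
\end{corollary}
\begin{proof}
Let $j=\lfloor k/6\rfloor$. Take the disjoint union of an arbitrary graph on
$j$ vertices with the $(k-j)$-vertex pattern from the last statement of
Theorem~\ref{thm:main}. Non-isomorphic choices of the first graph give
non-isomorphic patterns, and there are at least $2^{\binom j2}/j!$ such
choices. By Theorem~\ref{thm:module}, the exponent is at most
$j+(2-\sqrt2)(k-j)+3\le0.655k+3$.
\end{proof}

\section{Reductions from cliques}

The next proposition is a special case of a theorem of Dalirrooyfard, Vuong
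and Vassilevska Williams \cite{DVV19}. We include the short argument for
completeness.

\begin{proposition}\label{prop:lower}
Given an $n$-vertex graph $G$, we can construct in $O(n^2)$ time a graph $G'$
on $kn$ vertices such that $G'$ has a copy of $S_{a,b}$ if and only if $G$
has an $(a+1)$-clique.
\end{proposition}
\begin{proof}
Let $c(i)=\min\{i,a+1\}$. The vertex set of $G'$ is $V\times\{1,\dots,k\}$.
Join $(u,i)$ and $(v,j)$ when $c(i)\ne c(j)$ and $\{u,v\}\in E$. If
$v_1,\dots,v_{a+1}$ form a clique in $G$, then the $k$ vertices
$(v_{c(i)},i)$ induce $S_{a,b}$. Conversely, a copy of $S_{a,b}$ contains an
$(a+1)$-clique, and the first coordinates of its vertices form an
$(a+1)$-clique in $G$.
\end{proof}

\begin{corollary}\label{cor:tight}
Let $(2-\sqrt2)k+2\le t\le k$. Assume that for no $\delta>0$ does $t$-clique
have a combinatorial $O(n^{t-\delta})$ time algorithm. Then the optimal
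exponent of combinatorial algorithms that detect an induced $S_{t-1,k-t+1}$
is exactly $t$.
\end{corollary}
\begin{proof}
Combine Theorem~\ref{thm:main} and Proposition~\ref{prop:lower}.
\end{proof}

\section{Discussion}

Our saving is specific to detection. It is shown in \cite{BKS18} that an
algorithm for counting the induced copies of any one $k$-vertex pattern can
be used to count $k$-cliques, with $O(n^{k-1})$ additional combinatorial
work. So under the combinatorial clique hypothesis, counting the patterns of
Theorem~\ref{thm:main} requires exponent $k$, while detecting them requires
only exponent $t$.

For $a<\sqrt2\,b$, our upper bound does not in general match the known lower
bound. By \cite{DVV19}, the pattern $S_{a,b}$ is at least as hard as a clique
of size $\max\{a+1,b\}$. In the balanced case this leaves the combinatorial
exponent between $k/2+1$ and $5k/8+2$. Is the true exponent
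$\max\{a,b\}+O(1)$ for all $a$ and $b$? A complete split graph always has a
clique or an independent set on half of its vertices, so an exponent below
$k/2$ would call for a different family of patterns.

We have not tried to optimize the constants, and $M$ is doubly exponential in
$k$. Our algorithm also makes no calls to a clique algorithm. It would be
interesting to know whether the patterns of Theorem~\ref{thm:main} reduce to
$t$-clique, so that algebraic speed-ups for $t$-clique would transfer to
them.

\begin{thebibliography}{99}

\bibitem{AAF26}
A.~Abboud, S.~Akmal and N.~Fischer.
A truly subcubic combinatorial algorithm for induced 4-cycle detection.
arXiv:2507.18845, 2025.

\bibitem{AASW26}
A.~Abboud, S.~Akmal, R.~Safier and N.~Wallheimer.
Lower bounds for structured OMv, APSP, and triangle detection.
arXiv:2611.39095, 2026.

\bibitem{AK26}
P.~Agrawal and B.~Komarath.
Faster algorithms for finding small induced patterns in sparse host graphs.
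arXiv:2610.00567, 2026.

\bibitem{BKS18}
M.~Bl\"aser, B.~Komarath and K.~Sreenivasaiah.
Graph pattern polynomials.
In \emph{FSTTCS}, 2018. arXiv:1809.08858.

\bibitem{CEVW26}
K.~Censor-Hillel, T.~Even, V.~Vassilevska Williams and N.~Wallheimer.
Witness-sensitive detection of induced diamonds.
arXiv:2605.09006, 2026.

\bibitem{DV22}
M.~Dalirrooyfard and V.~Vassilevska Williams.
Induced cycles and paths are harder than you think.
In \emph{FOCS}, 2022. arXiv:2209.01873.

\bibitem{DVV19}
M.~Dalirrooyfard, T.~D. Vuong and V.~Vassilevska Williams.
Graph pattern detection: Hardness for all induced patterns and faster
non-induced cycles.
In \emph{STOC}, 2019. arXiv:1904.03741.

\bibitem{EG04}
F.~Eisenbrand and F.~Grandoni.
On the complexity of fixed parameter clique and dominating set.
\emph{Theoretical Computer Science}, 326:57--67, 2004.

\bibitem{ES35}
P.~Erd\H{o}s and G.~Szekeres.
A combinatorial problem in geometry.
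\emph{Compositio Mathematica}, 2:463--470, 1935.

\bibitem{FS11}
J.~Fox and B.~Sudakov.
Dependent random choice.
\emph{Random Structures \& Algorithms}, 38:68--99, 2011.

\bibitem{GHS02}
A.~Gy\'arf\'as, A.~Hubenko and J.~Solymosi.
Large cliques in $C_4$-free graphs.
\emph{Combinatorica}, 22:269--274, 2002.

\bibitem{IR78}
A.~Itai and M.~Rodeh.
Finding a minimum circuit in a graph.
\emph{SIAM Journal on Computing}, 7:413--423, 1978.

\bibitem{KKM00}
T.~Kloks, D.~Kratsch and H.~M\"uller.
Finding and counting small induced subgraphs efficiently.
\emph{Information Processing Letters}, 74:115--121, 2000.

\bibitem{KST54}
T.~K\H{o}v\'ari, V.~T. S\'os and P.~Tur\'an.
On a problem of K.~Zarankiewicz.
\emph{Colloquium Mathematicum}, 3:50--57, 1954.

\bibitem{LTTZ18}
P.-S. Loh, M.~Tait, C.~Timmons and R.~Zhou.
Induced Tur\'an numbers.
\emph{Combinatorics, Probability and Computing}, 27:274--288, 2018.

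\bibitem{NP85}
J.~Ne\v{s}et\v{r}il and S.~Poljak.
On the complexity of the subgraph problem.
\emph{Commentationes Mathematicae Universitatis Carolinae}, 26:415--419,
1985.

\bibitem{OAI26}
OpenAI.
An upper bound of 9/4 for the matrix multiplication exponent.
Preprint, \texttt{github.com/openai/math}, October 2026.

\bibitem{Vas08}
V.~Vassilevska.
\emph{Efficient Algorithms for Path Problems in Weighted Graphs}.
PhD thesis, Carnegie Mellon University, 2008.

\end{thebibliography}

\appendix

\section{Omitted Proofs}

\begin{proof}[Proof of Proposition~\ref{prop:peel}]
Maintain a set $X'$, initially equal to $X$. For
$j=\lceil\log_2n\rceil,\dots,1,0$, make one pass through $\F$. When the
current set $S$ satisfies $|S\cap X'|\ge2^j\tau$, output $S\cap X'$ as the
next piece and delete it from $X'$. After the last pass, let $Z=X'$. Each
pass takes $O((|\F|+1)n)$ time, and the first property holds by construction.

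The set $X'$ only shrinks. So after pass $j$, we have $|S\cap X'|<2^j\tau$
for all $S\in\F$. The case $j=0$ is the second property.

Throughout pass $j$, we have $|S\cap X'|<2^{j+1}\tau$ for all $S\in\F$. In
the first pass this holds because $2^{j+1}\tau>n$, and in later passes it
follows from the previous paragraph. Suppose that $C_i$ is output in pass
$j$. Just before it is deleted, $X'$ contains $C_i\cup\dots\cup C_T$. Hence
\[
 |S\cap(C_i\cup\dots\cup C_T)|<2^{j+1}\tau\le2|C_i|
\]
for all $S\in\F$, which is the third property.
\end{proof}

\end{document}
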